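\documentclass[10pt,a4paper,leqno]{amsart}
\usepackage{amsfonts,amssymb,amsthm,mathrsfs}
\usepackage[T1]{fontenc}

\theoremstyle{definition}
\newtheorem{rem}[subsection]{Remark}
\theoremstyle{plain}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\numberwithin{equation}{subsection}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\cG}{\mathscr{G}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\mult}{\mathrm{mult}}
\newcommand{\sep}{\mathrm{sep}}
\newcommand{\ra}{\rightarrow}
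\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title[A converse to Igusa's theorem]{A converse to Igusa's theorem: Hecke-equivariant covers of Siegel varieties in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the moduli space of principally polarized abelian varieties of dimension $g$ over $\overline{\F}_p$. By theorems of Igusa, Faltings--Chai and Ekedahl, its monodromy representation on the Tate modules, the $p$-adic one included, is surjective. We characterize the kernel of this representation, for all $g$ and all $p$. A finite separable cover, with arbitrary ramification, is equivariant for the Hecke correspondences at almost all primes if and only if it is dominated by the level structures and the Igusa tower. As an application, a semisimple local system whose Frobenius traces depend only on the zeta function of the abelian variety comes, up to sign, from the Tate modules.
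\end{abstract}

\maketitle

\section{Introduction}

\subsection{} Igusa showed that the $p$-power torsion of the generic elliptic curve in characteristic $p$ has monodromy group $\Z_p^\times$ \cite{Ig}. The \emph{image} of $p$-adic monodromy is now well understood. It is $\GL_g(\Z_p)$ over the ordinary locus of a Siegel variety \cite{FC,Ek}, and it is known over central leaves of Shimura varieties \cite{CO2,vHX,KS}. For the universal deformation of a connected Barsotti-Tate group, surjectivity is due to Tian \cite{Ti}, Strauch \cite{Str} and Lau \cite{La}. See \cite{Bh} for recent local results.

This paper is about the \emph{kernel}. The ordinary locus has a great many wildly ramified covers, and one would like to know what distinguishes those of the Igusa tower. A natural answer is their symmetry under Hecke correspondences. Over $\mathbb{C}$, rigidity statements of this kind are provided by the congruence subgroup property and by Margulis's superrigidity for commensurators \cite{Ma2}. In characteristic $p$, Ihara \cite{Ih} used the former to determine the unramified covers of modular curves in which the supersingular points split. His method lifts the cover to characteristic $0$, and this is not available for wild covers such as the Igusa tower itself. We prove that Hecke symmetry does characterize the tower, in every dimension and with no condition on the ramification.

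\subsection{}\label{setup} Let $k=\overline{\F}_p$ and $g\geq 1$. For $N\geq 3$ prime to $p$, let $X_N$ be the moduli space over $k$ of principally polarized abelian varieties of dimension $g$ with a symplectic level $N$ structure. Let $S$ be a finite set of primes containing $p$, and $S'=S-\{p\}$. Let $F^S$ be the union of the function fields $k(X_N)$ for $N$ prime to $S$. The Hecke correspondences outside $S$ define an action on $F^S$ of the group
\[H=\Sp_{2g}(\A_f^S).\]
The Tate modules of the generic abelian variety at the primes in $S$ give a representation
\begin{equation}\label{rho}
\rho:\Gal(F^{S,\sep}/F^S)\longrightarrow \GL_g(\Z_p)\times\prod_{\ell\in S'}\Sp_{2g}(\Z_\ell),
\end{equation}
which is surjective \cite[IV.5, V.7]{FC}. Let $F$ be the fixed field of its kernel. It does not depend on $S$. The action of $H$ extends naturally to $F$ and commutes with $\Gal(F/F^S)$.

\begin{thm}\label{main}
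\emph{(i)} Let $L$ be a finite separable extension of $F^S$. The action of $H$ extends to an action on $L$ if and only if $L$ embeds in $F$ over $F^S$.

\emph{(ii)} Let $L$ be a finite separable extension of $F$ such that each element of $H$ extends to an automorphism of $L$. Then $[L:F]\leq 2$.
\end{thm}

Thus $\rho$ becomes an isomorphism when the Galois group is replaced by the fundamental group of the category of Hecke-equivariant covers. In (ii) no compatibility between the extensions is assumed. For odd $p$ the bound is attained by adjoining a theta constant (\ref{theta}). The theorem has the following consequence, whose statement does not involve Hecke correspondences.

\begin{cor}\label{traces}
Let $V$ be a dense open subscheme of a model of $X_N$ over $\F_q$ carrying the universal abelian scheme. Let $\ell$ be any prime, possibly $p$, and let $\tau:\pi_1(V)\ra\GL_n(\overline{\Q}_\ell)$ be a continuous semisimple representation. Assume that, for each $r$, the trace of Frobenius at an ordinary point $x\in V(\F_{q^r})$ depends only on the zeta function of the abelian variety $A_x$. Then $\tau(\Gal(F^{\sep}/F))$ has order at most $2$. In particular, if $\tau$ is irreducible, its geometric monodromy factors modulo $\pm1$ through the action on the Tate modules.
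\end{cor}

For $\tau$ of finite image this is a reciprocity law. If the Frobenius classes in a Galois cover of $X_N$ are isogeny invariants, then, geometrically and up to a quadratic extension, the cover is defined by torsion points.

\subsection{} The proof has three steps.

For $g=1$, Castelnuovo's inequality bounds by $2$ the average multiplicity with which Hecke correspondences fix the supersingular points. The Igusa tower attains this bound in the limit, and any further cover would exceed it. The inequality refines a fact proved by Hallouin--Perret \cite{HP}, also with the Hodge index theorem, and by Krishnamoorthy \cite{Kr}: a correspondence without a core has at most one finite \'etale orbit.

For $g\geq2$, restriction to curves is not enough, since wild ramification can vanish along special curves. The second step shows that a cover stable under $H$ is automatically stable under $\GL_g(\Q_p)$. It uses the stabilizers of CM points, as do the irreducibility proofs of Chai--Oort and Hida \cite{CO2,Hi}, together with Chebotarev's theorem.

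In the third step, an element of $\GL_g(\Q_p)$ contracts the deformation space of an almost ordinary point onto a curve. It plays the role of the partial Frobenius in Drinfeld's lemma \cite{Dr}. This determines the ramification in codimension one, and Grothendieck's connectedness theorem gives the global monodromy.

We treat only Siegel varieties. The second step is global, and we do not prove the local analogue for the deformation spaces of \cite{Ti}.

\subsection{} Section 2 recalls the Hecke action on the Igusa tower, and Section 3 collects the group theory. Section 4 treats $g=1$. Sections 5 and 6 contain the second and third steps. The proofs of \ref{main} and \ref{traces} are completed in Section 7.

\subsection{Notations} We fix an isomorphism $\widehat{\Z}^p(1)\simeq\widehat{\Z}^p$ over $k$. Abelian schemes are principally polarized. An \emph{isometry} is a quasi-isogeny which preserves the polarizations exactly. From now on a \emph{cover} is a finite \'etale morphism, and it is \emph{split} if it is a disjoint union of copies of the base. We identify the covers of a scheme with those of its perfection. We write BT-group for Barsotti-Tate group. Groups act on schemes on the right.

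\section{Review of the Igusa Tower}

\subsection{}\label{tower} Let $\bI=\bI_g$ be the perfect $k$-scheme classifying ordinary abelian schemes $A$ of dimension $g$ with a symplectic basis of the prime-to-$p$ Tate module and a basis of the Tate module of $A[p^\infty]^{\et}$. It is integral, and its function field is the perfection of $F$. Over the perfected ordinary moduli stack it is a torsor under $\bK=\Sp_{2g}(\widehat{\Z}^p)\times\GL_g(\Z_p)$.

Over a perfect base, $A[p^\infty]$ is the product of its \'etale part and of the dual of that part. Hence $\bI$ also classifies, up to isometry, ordinary abelian schemes with bases of the \emph{rational} Tate modules (cf. \cite[4.3]{CS}). This gives an action on $\bI$ of
\[\bG=H\times J,\qquad J=J_g=\GL_g(\Q_p)\times\prod_{\ell\in S'}\Sp_{2g}(\Q_\ell).\]
We will use the following properties.

(a) The stabilizer of $x\in\bI(k)$ is the group of self-isometries of $A_x$.

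(b) Let $\zeta\in\bG$ be the scalar matrix $p\in\GL_g(\Q_p)$, and let $K\subset\bG$ be a small compact open subgroup. Then $\bI/K$ is the perfection of a smooth irreducible variety. For $r$ sufficiently divisible, $\zeta^r$ acts on it as the Frobenius of a model over $\F_{p^{2r}}$. Indeed, the Frobenius isogeny $A\ra A^{(p^{2r})}$ divided by $p^r$ is an isometry.

(c) Products of elliptic curves give a morphism $\bI_1^g\ra\bI$, equivariant for the subgroup $\SL_2(\A_f^S)^g\times J_1^g$ of $\bG$.

\begin{lemma}\label{index}
The group $H$ is perfect and has no proper subgroup of finite index. Every subgroup of finite index of a compact open subgroup of $\bG$ is open.
\end{lemma}

\begin{proof}
Let $N^\pm$ be two opposite maximal unipotent subgroups of $\Sp_{2g}$. Over a local ring, every symplectic matrix is a product of boundedly many elements of $N^\pm$. So $H$ is generated by the groups $N^{\pm}(\A_f^S)$, which are divisible and are generated by their commutators with the diagonal torus. This proves the first assertion.

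For the second, fix $m\geq1$. In each local factor the $m$-th powers contain an open subgroup. By the same factorization, they generate the product of the $\Sp_{2g}(\Z_\ell)$ over any set of primes not dividing $m$.
\end{proof}

\subsection{}\label{descent} Every cover $Y$ of $\bI$ comes from some $\bI/K$. So a small compact open subgroup $K$ acts on $Y$ and commutes with $\Aut(Y/\bI)$. Any other lift of the action of $K$ differs from this one by a homomorphism to $\Aut(Y/\bI)$. By \ref{index} the two agree near $1$. Thus all the actions considered below are continuous, and we may take quotients by compact subgroups.

\begin{lemma}\label{commute}
Let $Y\ra\bI$ be a connected torsor under a finite group $Q$, with an action of $H$ commuting with $Q$. Then every automorphism $\alpha$ of $Y$ lying over an element of $J$ commutes with $H$.
\end{lemma}

\begin{proof}
The map $h\mapsto\alpha h\alpha^{-1}h^{-1}$ is a homomorphism $H\ra Q$. It is trivial by \ref{index}.
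\end{proof}

\begin{lemma}\label{chai}
Let $L$ be a finite \'etale $F$-algebra to which each element of $H$ extends. Then $L$ comes from a cover of $\bI$.
\end{lemma}

\begin{proof}
The branch locus of $L$ in $\bI$ is stable under $H$ and comes from a proper closed subset of some $\bI/K$. Its image in the ordinary locus of $X_N$ is a proper closed subset, stable under the Hecke correspondences of $\Sp_{2g}(\Q_\ell)$ for almost all $\ell$. By Chai's theorem (\cite{Ch}, \cite[\S9]{CO1}), the orbit of every ordinary point under these correspondences is dense. So the branch locus is empty.
\end{proof}

The ``if'' part of \ref{main}(i) is clear. By \ref{chai} applied to $L\otimes_{F^S}F$, the ``only if'' part follows from the next statement.

\begin{thm}\label{split}
Every $H$-equivariant cover of $\bI$ is split.
\end{thm}

\subsection{}\label{galois} To an equivariant cover of degree $n$ is attached an equivariant torsor under the symmetric group. By \ref{index}, $H$ preserves each connected component of this torsor. So to prove \ref{split}, it suffices to show that $Q=1$ for every $Y$ as in \ref{commute}.

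\section{Lemmas on Central Extensions}

\begin{lemma}\label{steinberg}
Let $g\geq2$. Consider central extensions with finite kernel $Q$.

\emph{(i)} An extension of $\Sp_{2g}(\Q_\ell)$ which splits over the subgroup $\SL_2(\Q_\ell)$ of a long root is split.

\emph{(ii)} An extension of $\GL_g(\Q_p)$ which splits over the diagonal torus is split.

\emph{(iii)} An extension of $J_g$ which splits over $J_1^g$ is split.
\end{lemma}

\begin{proof}
The group of points of a unipotent subgroup is an iterated extension of $\Q$-vector spaces, so it has no higher cohomology with coefficients in $Q$. Hence it lifts uniquely. The lifted root elements $x_\alpha(t)$ therefore satisfy the defining relations of the Steinberg group, and conjugation acts on them by the usual formulas. Put
\[w_\alpha(a)=x_\alpha(a)x_{-\alpha}(-a^{-1})x_\alpha(a),\qquad h_\alpha(a)=w_\alpha(a)w_\alpha(1)^{-1}.\]
By \cite[\S6--7]{St} and \cite[\S5]{Mat}, the $x_\alpha(t)$ define a splitting over $\Sp_{2g}$ or $\SL_g$ as soon as $h_\alpha$ is multiplicative for one long root $\alpha$. This proves (i).

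For (ii), let $d(a)$ be the lift of $\mathrm{diag}(a,1,\dots,1)$ given by the splitting, and let $\alpha$ be the first simple root. Then $w_\alpha(a)=d(a)w_\alpha(1)d(a)^{-1}$, so
\[h_\alpha(a)=d(a)\cdot w_\alpha(1)d(a)^{-1}w_\alpha(1)^{-1}.\]
Both factors are homomorphisms to the inverse image of the torus, which is commutative. So the extension splits over $\SL_g(\Q_p)$. This splitting is unique, so its image is normal. Together with $d$ it gives a splitting over $\GL_g(\Q_p)$.

Statement (iii) follows. The lifts of two different factors of $J_g$ commute, since one of the two is perfect.
\end{proof}

We also need two known results on quaternion algebras. The first combines Margulis's theorem on normal subgroups \cite{Ma1} with the congruence subgroup property over semi-local rings \cite[\S9]{PR}. The second is a case of the main theorem of \cite{PR}.

\begin{thm}[Margulis, Prasad--Rapinchuk]\label{quaternion}
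Let $G$ be the norm one group of the quaternion algebra over $\Q$ ramified at $p$ and $\infty$.

\emph{(i)} Let $K'\subset\prod_{\ell\in S'}G(\Q_\ell)$ be a compact open subgroup. The profinite completion of $G(\Q)\cap K'$ is $G(\Q_p)\times K'$.

\emph{(ii)} The topological central extensions of $G(\A)$ by $\mathbb{R}/\Z$ which split over $G(\Q)$ form a group of order at most $2$.
\end{thm}

\section{Proof of Theorem \ref{split} in Dimension One}

\subsection{}\label{curve} In \ref{curve}--\ref{endcurve} we take $g=1$. Let $Y$ and $Q$ be as in \ref{commute}. Choose an open subgroup $K'\subset\prod_{\ell\in S'}\SL_2(\Z_\ell)$ and an integer $n_0\geq2$ such that $K'\times(1+p^{n_0}\Z_p)$ acts on $Y$ as in \ref{descent}.

For $n\geq n_0$, let $I_n$ be the limit, over the compact open subgroups $K\subset H$, of the smooth complete Igusa curves of level $p^n$ and prime-to-$p$ level $K\times K'$. The torsor $Y$ descends to the ordinary locus of $I_n$. Let $Y_n$ be the normalization of $I_n$ in it. By \ref{commute}, the group $H\times Q\times\Delta_n$ acts on $Y_n$, where $\Delta_n=\Gal(I_n/I_{n_0})$.

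Fix a supersingular elliptic curve with a symplectic basis of its prime-to-$p$ Tate module. Its group of self-isometries is $G(\Q)$, with $G$ as in \ref{quaternion}. The basis identifies $G(\A_f^p)$ with $\SL_2(\A_f^p)$. The Igusa curves are totally ramified at supersingular points, so we get a point $z$ of $I_n$. Its stabilizer in $H$ is $\Gamma=G(\Q)\cap K'$.

Let $R_n$ be the completed local ring of $I_n/K$ at $z$, and $B_n$ the product of the completed local rings of $Y_n/K$ above $z$. They do not depend on the small subgroup $K$, and $\Gamma$ acts on them. The action on $R_n$ comes from the continuous action of $G(\Q_p)$ on the deformations of the formal group.

\subsection{} Let $B=\prod_yB_y$ be a finite product of rings isomorphic to $k[[t]]$. For a $k$-automorphism $\gamma$ of $B$, let $i_B(\gamma)$ be the length of its fixed subscheme. If a group $\Lambda$ acts on $B$, let $\Lambda_{y,m}$ be the subgroup which fixes $y$ and acts trivially on $B_y/\m_y^m$. As a function on $\Lambda$,
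\begin{equation}\label{sum}
i_B=\sum_y\sum_{m\geq1}\mathbf{1}_{\Lambda_{y,m}}.
\end{equation}
If a finite group $P$ acts generically freely on $B$ and commutes with $\gamma$, then
\begin{equation}\label{quotient}
i_{B^P}(\gamma)=\frac1{|P|}\sum_{\sigma\in P}i_B(\gamma\sigma).
\end{equation}
Indeed, the diagonal of the quotient pulls back to the sum of the graphs of the $\sigma$ (cf. \cite[Chap. IV, Prop. 3]{Se}).

\begin{lemma}\label{finite}
Let $B$ be the normalization of $R_n$ in a $Q$-torsor over its fraction field. Let $\Lambda$ be a group acting on $B$, commuting with $Q$, and acting on $R_n$ through $G(\Q_p)$. Then each $\Lambda_{y,m}$ has finite index in $\Lambda$.
\end{lemma}

\begin{proof}
The $\gamma\in\Lambda$ with $i_{R_n}(\gamma)\geq m|Q|$ form a subgroup of finite index. For such a $\gamma$, formula \eqref{quotient} gives $\sigma\in Q$ and $y'$ with $\gamma\sigma\in(\Lambda\times Q)_{y',m}$. After conjugating by $Q$ we may assume $y'=y$. So $(\Lambda\times Q)_{y,m}$ has finite index in $\Lambda\times Q$.
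\end{proof}

By \ref{finite} and \ref{quaternion}(i), the action of $\Gamma$ on $B_n$ extends continuously to $G(\Q_p)\times K'$. The factor $K'$ acts trivially on every $R_n$, so it acts on $B_{n_0}$ through a finite group. Shrinking $K'$ does not change the rings, so we may assume that $K'$ acts trivially on $B_{n_0}$, hence on all $B_n$. For $B=R_n$ or $B_n$, we put
\[c(B)=\int_{G(\Q_p)}i_B(\gamma)\,d\gamma,\]
where the Haar measure has total mass $1$. By \eqref{sum},
\begin{equation}\label{orbits}
c(B)=\sum_{y\bmod\Gamma}\ \sum_{m\geq1}\frac1{[\Gamma_{y,1}:\Gamma_{y,m}]}.
\end{equation}

\begin{prop}\label{castelnuovo}
We have $c(B_n)\leq2$ and $c(R_n)\leq 2$.
\end{prop}

\begin{proof}
The second inequality is the case $Q=1$ of the first. Fix a small $K\subset H$, and elements $h_1,\dots,h_s\in H$ distinct modulo $\pm K$. Put $C_0=Y_n/K$ and $C=Y_n/\bigcap_ih_iKh_i^{-1}$. These are connected smooth projective curves.

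The $h_i$ define maps $\pi_i:C\ra C_0$. They have the same degree $d$, because $H$ is unimodular. They are distinct, because the generic elliptic curve has no self-isometry other than $\pm1$. Their graphs $C_i\subset C\times C_0$ satisfy $C_i^2=d\chi(C_0)$. Castelnuovo's inequality $(\sum C_i)^2\leq2ds^2$ gives
\[\sum_{i\neq j}C_i\cdot C_j\leq2ds^2-ds\chi(C_0).\]

Let $y\in Y_n$ lie above $z$. The orbit $yH$ has a finite image in $C_0$, with $a_y$ points say. Since $K$ acts freely on the supersingular points, its image in $C$ has $da_y$ points. At the point $yh$, the maps $\pi_i$ and $\pi_j$ agree modulo $\m^m$ if $hh_i$ and $hh_j$ have the same class in $\Gamma_{y,m}\backslash H/K$. This set has at most $a_y[\Gamma_{y,1}:\Gamma_{y,m}]$ elements. By Cauchy--Schwarz, the number of such ordered pairs with $i\neq j$ is at least
\[\frac{s^2}{a_y[\Gamma_{y,1}:\Gamma_{y,m}]}-s.\]
Points above $z$ which are distinct modulo $\Gamma$ have distinct $H$-orbits. So for every $m_0$,
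\[\sum_{i\neq j}C_i\cdot C_j\geq\sum_{y\bmod\Gamma}\ \sum_{m\leq m_0}\Bigl(\frac{ds^2}{[\Gamma_{y,1}:\Gamma_{y,m}]}-dsa_y\Bigr).\]
Divide by $ds^2$, let $s\ra\infty$ and then $m_0\ra\infty$, and use \eqref{orbits}.
\end{proof}

\begin{lemma}\label{two}
We have $\lim_nc(R_n)=2$.
\end{lemma}

\begin{proof}
Let $\cG$ be the universal formal group over the deformation ring $k[[u]]$. The coordinate $x$ of the universal generator of the kernel of $V^n:\cG^{(p^n)}\ra\cG$ is a uniformizer of $R_n$, and $u$ has valuation $p^{n-1}(p-1)$ \cite[proof of Thm. 5.7]{Ti}. Modulo $u$, an element of $G(\Q_p)$ acts on $x$ through the corresponding automorphism of the special fiber of $\cG^{(p^n)}$.

Let $\mathfrak{P}$ be the maximal ideal of the endomorphism ring of the supersingular formal group, and $G_j=G(\Q_p)\cap(1+\mathfrak{P}^j)$. An element of $\mathfrak{P}^j$ is a power series of order at least $p^j$. Hence
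\[i_{R_n}(\gamma)\geq\min\bigl(p^j,\,p^{n-1}(p-1)\bigr)\qquad\text{for }\gamma\in G_j.\]
The reduced norm maps $1+\mathfrak{P}^j$ onto $1+p^{\lceil j/2\rceil}\Z_p$. So $G_j$ has index $(p+1)p^{2j-1-\lceil j/2\rceil}$ for $j\geq1$, and
\[\liminf_nc(R_n)\geq1+\sum_{j\geq1}\frac{p^j-p^{j-1}}{[G(\Q_p):G_j]}=1+\frac{p-1}{p+1}\sum_{j\geq1}p^{-\lfloor j/2\rfloor}=2.\]
We conclude by \ref{castelnuovo}.
\end{proof}

\subsection{Proof of \ref{split} for $g=1$}\label{endcurve} Assume $Q\neq1$. The compact group $\Lambda=G(\Q_p)\times Q\times\Delta_n$ acts on $B_n$. Let $v_{y,m}\in\ell^2(\Lambda/\Lambda_{y,m})$ be the average under $G(\Q_p)$ of the characteristic function of the base point. For $P=1$, $Q$, $\Delta_n$ or $Q\times\Delta_n$, let $e_P$ be the orthogonal projector onto the $P$-invariants. By \eqref{sum} and \eqref{quotient},
\[c(B_n^P)=\sum_{y,m}\|e_Pv_{y,m}\|^2.\]
The projectors $e_Q$ and $e_{\Delta_n}$ commute. Therefore
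\begin{align*}
c(B_n)-c(R_n)&=\sum_{y,m}\|(1-e_Q)v_{y,m}\|^2\\
&\geq\sum_{y,m}\|e_{\Delta_n}(1-e_Q)v_{y,m}\|^2=c(B_{n_0})-c(R_{n_0}).
\end{align*}

We claim that the last number is positive. An element of $G(\Q_p)$ which acts trivially on $k[[u]]$ lifts to $\cG$. Since $\cG$ has generic height one, this element lies in $\Z_p^\times$, so it is $\pm1$. As $-1$ acts non-trivially on $R_{n_0}$, the group $G(\Q_p)$ acts faithfully on $R_{n_0}$.

Now take $n=n_0$. For fixed $y$, the groups $\Lambda_{y,m}$ then have trivial intersection. So they lie in the open subgroup $G(\Q_p)\times1$ for large $m$, and for such $m$ the vector $v_{y,m}$ is not $Q$-invariant. This proves the claim.

By \ref{two} we get $c(B_n)>2$ for large $n$, which contradicts \ref{castelnuovo}. \qed

\begin{cor}\label{product}
For any $g$, an $H$-equivariant torsor over $\bI$ under a finite group $Q$ becomes split over $\bI_1^g$.
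\end{cor}

\begin{proof}
The pullback descends to $C^g$, where $C=\bI_1/K$. By the case $g=1$, its monodromy along any coordinate curve through a $k$-point factors through a homomorphism $K\ra Q$. The group $K$ is topologically finitely generated, so there are finitely many such homomorphisms. After shrinking $K$, the torsor is split on all coordinate curves.

It is then split on the geometric generic fiber of $C\times C^{g-1}\ra C^{g-1}$. The group $\pi_1(C^g)$ is generated by the fundamental groups of this fiber and of a section $\{c\}\times C^{g-1}$. We conclude by induction on the number of factors.
\end{proof}

\section{From Isogenies Outside $S$ to All Isogenies}

\begin{prop}\label{lift}
Let $Y$ and $Q$ be as in \ref{commute}. Every $\gamma\in J$ lifts to an automorphism of $Y$, and the induced automorphism of $Q$ preserves each conjugacy class.
\end{prop}

\begin{proof}
The elements with this property form a subgroup, and $J$ is generated by its split maximal tori. So we may assume that $\gamma$ lies in such a torus $T_0$.

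By \ref{descent}, $Y$ descends to some $\bI/K$, and it is defined there over a finite field, together with the action of $Q$. By \ref{tower}(b) and \ref{commute}, a subgroup
\[\bG_1=H\times K_S\times\zeta^{r\Z}\subset\bG,\]
with $K_S\subset J$ compact open and $r\geq 1$, acts on $Y$ and commutes with $Q$. Let $Y'=\gamma^*Y$, so that $Y'_x=Y_{x\gamma}$. An element $b\in\gamma\bG_1\gamma^{-1}$ acts on $Y'$ as $\gamma^{-1}b\gamma$ acts on $Y$.

Let $W$ be a connected component of $Y\times_{\bI}Y'$, and $Q_W\subset Q\times Q$ its Galois group. It is enough to show that
\begin{equation}\label{conj}
(\sigma,\sigma')\in Q_W\ \Longrightarrow\ \sigma\text{ and }\sigma'\text{ are conjugate in }Q.
\end{equation}
Indeed, $Q_W$ surjects onto both factors, so it is then the graph of an automorphism of $Q$ which preserves conjugacy classes. Hence $W$ is the graph of an isomorphism $Y\simeq\gamma^*Y$.

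Let $\bG_2$ be the stabilizer of $W$ in $\bG_1\cap\gamma\bG_1\gamma^{-1}$. It is open and contains a power of $\zeta$. Choose $\kappa\in T_0\cap K_S\cap\bG_2$ with distinct eigenvalues in each component. Choose a compact open subgroup $K''\subset\bG_2$ normalized by $\kappa$. We take it so small that, for every $\kappa'\in\kappa K''$, each component of $\kappa'$ in $J$ has distinct eigenvalues and the centralizer of $\kappa'$ in $J$ meets $\gamma K_S$. This is possible, because an element close to $\kappa$ is conjugate into $T_0$ by an element close to $1$.

The scheme $W/K''$ is the perfection of an irreducible variety. For $j$ sufficiently divisible, $\zeta^j$ acts on it as the Frobenius of a model over a finite field over which $\kappa$ and $Q_W$ are defined. For $j$ large, Chebotarev's theorem gives $w=(y,y')\in W(k)$ and $\kappa'\in\kappa K''$ such that
\[w\pi=w(\sigma,\sigma'),\qquad\text{where }\pi=\zeta^j\kappa'^{-1}.\]
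Let $x\in\bI(k)$ be the image of $w$. Then $\pi$ fixes $x$, so it is a self-isometry of $A_x$.

The algebra $\Q[\pi]\subset\End(A_x)\otimes\Q$ is stable under the Rosati involution. Let $T$ be its torus of unitary elements. We claim that $\prod_{v\in S}T(\Q_v)$ is the whole centralizer of $\kappa'$ in $J$. At $\ell\in S'$, this holds because $\pi$ has $2g$ distinct eigenvalues. At $p$, it has $g$ distinct eigenvalues of valuation $j$ on the \'etale part, and their inverses on the multiplicative part. So $\Q[\pi]\otimes\Q_p$ is the product of two copies of the commutant of $\kappa'_p$, exchanged by the involution, and the claim holds at $p$ as well.

By Hilbert's Theorem 90, the elements $a/\bar a$ with $a\in\Q[\pi]^\times$ are dense in $\prod_{v\in S}T(\Q_v)$. Hence there is $t\in T(\Q)\subset\bG$ such that $b=t^{-1}\gamma$ lies in $H\times K_S$. Since $t$ fixes $x$ and commutes with $\pi$, we have
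\[xb=x\gamma,\qquad b^{-1}\pi b=\gamma^{-1}\pi\gamma.\]
Thus $b\in\bG_1$ gives an isomorphism of $Q$-torsors $Y_x\ra Y'_x$ which is compatible with the actions of $\pi$. As $y\pi=y\sigma$ and $y'\pi=y'\sigma'$, this proves \eqref{conj}.
\end{proof}

\section{Ramification of Covers Invariant Under All Isogenies}

\subsection{} In this section $g\geq2$. Let $Z\ra\bI$ be a torsor under a finite group $M$, with an action of the whole group $\bG$ commuting with $M$. Dividing by $\bK$, we obtain an $M$-torsor $Z(A)$ over the base of every ordinary abelian scheme $A$, compatible with base change.

Fix $N\geq3$ prime to $p$. Let $D\subset X_N$ be the non-ordinary locus, $Z_N$ the resulting torsor over $X_N-D$, and $\overline{Z}$ the normalization of $X_N$ in $Z_N$.

\begin{lemma}\label{invariant}
Let $A$ and $A'$ be ordinary abelian schemes over a normal integral $k$-scheme. If their generic fibers are isometric, then $Z(A)\simeq Z(A')$.
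\end{lemma}

\begin{proof}
We may assume that the base is a field. A choice of bases over an algebraic closure gives a geometric point $x$ of $\bI$. An element $s$ of the Galois group acts on the fiber $Z_x$ of $Z(A)$ by $z\mapsto s(z)r(s)^{-1}$, where $r(s)\in\bK$ is its matrix on the Tate modules. For $A'$ we have $x'=xb$ and $r'=b^{-1}rb$ for some $b\in\bG$. So $z\mapsto zb$ is Galois-equivariant.
\end{proof}

\begin{prop}\label{boundary}
The torsor $Z_N$ is unramified at the generic points of the boundary of a smooth toroidal compactification $X_N^{\mathrm{tor}}$.
\end{prop}

\begin{proof}
Every boundary divisor passes through a zero-dimensional stratum. The completed local ring there is $k[[q_1,\dots,q_m]]$, and the boundary is $\prod q_i=0$. Away from the boundary, the universal family is a Mumford quotient of $\mathbb{G}_m^g$ whose periods are monomials in the $q_i$ \cite[Chap. III, IV]{FC}.

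For $a$ prime to $p$, let $f_a$ be the substitution $q_i\mapsto q_i^{a^2}$. The identity of $\mathbb{G}_m^g$ induces an isogeny $f_a^*A\ra A$ which multiplies the polarization by $a^2$. Divided by $a$, it is an isometry. So $f_a^*Z(A)\simeq Z(A)$.

Consider the valuation $v$ given by $q_i$. Let $\mathfrak{d}$ be the different of $Z(A)$ at $v$ and $e$ its ramification index. The number $\delta=v(\mathfrak{d})-1+1/e$ vanishes if and only if the ramification is tame. By transitivity of differents, the tame base change $f_a$ multiplies $\delta$ by $a^2$. Hence $\delta=0$. Now take $a=e$. By Abhyankar's lemma $f_a^*Z(A)$ is unramified at $v$, so $Z(A)$ is unramified too.
\end{proof}

\subsection{}\label{almost} Let $z\in X_N(k)$ have $p$-rank $g-1$. Let $R$ be the completed local ring at $z$, $\m$ its maximal ideal, and $A$ the universal abelian scheme over $R$. The BT-group $\cG=A[p^\infty]$ has a filtration $\cG^{\mult}\subset\cG^\circ\subset\cG$. The middle piece $\cG'=\cG^\circ/\cG^{\mult}$ deforms the connected BT-group of dimension $1$ and height $2$. It is classified by a morphism
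\[r:\Spec R\ra\Spec k[[u]],\]
and $D$ is the locus $u=0$. By the Serre--Tate theorem, the deformations of the form $\cG^{\mult}\times\cG'\times\cG^{\et}$ give a section $i$ of $r$. In particular $u$ is part of a regular system of parameters of $R$.

\begin{prop}\label{contract}
Over $R[1/u]$ we have $Z(A)\simeq r^*i^*Z(A)$.
\end{prop}

\begin{proof}
We first construct an endomorphism of $R$ which contracts onto the section $i$. For $j\geq1$, let $C_j$ be the kernel of
\[\cG^\circ\xrightarrow{\ p^j\ }\cG^\circ\longrightarrow\cG^\circ/\cG^{\mult}[p^j].\]
It is finite flat of order $p^{2gj}$. It is isotropic in $A[p^{2j}]$, because $\cG^{\mult}$ is orthogonal to $\cG^\circ$. So $A/C_j$ is principally polarized, and $p^{-j}$ times the quotient map is an isometry, along which we transport the level structure. The operation $A\mapsto A/C_j$ is the $j$-th iterate of $A\mapsto A/C_1$.

Over a perfect field the filtration of $\cG$ splits, so this operation is invertible. It therefore permutes the points of $p$-rank $g-1$ over a finite field, and some iterate fixes $z$. That iterate defines an endomorphism $\varphi$ of $\Spec R$ such that $\varphi^*A$ is isometric to $A$. It preserves the middle piece up to isomorphism, and it preserves split deformations. Hence
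\[r\varphi=\varphi_0r,\qquad\varphi i=i\varphi_0\]
for an automorphism $\varphi_0$ of $\Spec k[[u]]$.

Let $\mathfrak{b}\subset R$ be the ideal of $i$. We claim that
\begin{equation}\label{tozero}
\text{for each }e,\qquad\varphi^{j*}(\mathfrak{b})\subset\m^e\quad\text{for large }j.
\end{equation}
The extensions $\cG$ of $\cG^{\et}$ by $\cG^\circ$, and $\cG^\circ$ of $\cG'$ by $\cG^{\mult}$, split over $k$. By rigidity \cite[1.1.3]{Ka}, their pushouts along $p^j$ split over $R/\m^e$ for large $j$. Now $\cG/C_j$ is obtained by pushing out along $p^j$, first on $\cG^\circ$ and then on $\cG^{\mult}$. So it is a split deformation over $R/\m^e$, which proves \eqref{tozero}.

Let $W$ be the cover of $\Spec R[1/u]$ which classifies isomorphisms of torsors $Z(A)\simeq r^*i^*Z(A)$. By \ref{invariant} we have $\varphi^*W\simeq W$. Let $B$ be the normalization of $R$ in $W$. It is finite over $R$, and $\varphi^*$ extends to an endomorphism $\Phi$ of $B$. On the finite \'etale $k((u))$-algebra $(B/\mathfrak{b}B)[1/u]$, the map $\Phi$ is bijective. Replacing $\varphi$ by a power, we may assume that $\Phi$ fixes all the idempotents of this algebra.

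The cover $i^*W$ has a tautological section. Lift its idempotent to an element $\varepsilon\in B[1/u]$. For some $c$ we have
\[\varepsilon\in u^{-c}B,\qquad\varepsilon^2-\varepsilon\in u^{-c}\mathfrak{b}B,\qquad\Phi(\varepsilon)-\varepsilon\in u^{-c}\mathfrak{b}B.\]
Since $\varphi^*u$ is a unit times $u$, the map $\Phi^j$ sends $u^{-c}\mathfrak{b}B$ into $u^{-c}\varphi^{j*}(\mathfrak{b})B$. By \eqref{tozero}, the sequence $\Phi^j(\varepsilon)$ converges in the finite $R$-module $u^{-c}B$. Its limit is an idempotent congruent to $\varepsilon$ modulo $\mathfrak{b}B[1/u]$. It cuts out a part of $W$ of degree one, that is, a section.
\end{proof}

Consequently, the completed local rings of $\overline{Z}$ above $z$ have the form $R\otimes_{k[[u]]}k[[t]]$. So exactly one component of the inverse image of $D$ passes through each point above $z$, and its inertia group is the monodromy group of $i^*Z(A)$.

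\subsection{}\label{connected} Recall that a scheme is \emph{connected in dimension $d$} if it cannot be disconnected by removing a closed subset of dimension $<d$. We use two forms of Grothendieck's connectedness theorem \cite[XIII \S2]{SGA2}. In the spectrum of a complete local domain of dimension $n$, the zero locus of $m$ non-units is connected in dimension $n-m-1$. In an irreducible projective variety of dimension $n$, an ample divisor is connected in dimension $n-2$.

\begin{prop}\label{superspecial}
Let $\tilde z\in\overline{Z}(k)$ lie above a superspecial point $z$. Then all the components of the inverse image of $D$ which pass through $\tilde z$ have the same inertia subgroup in $M$.
\end{prop}

\begin{proof}
We first show that the stabilizer $M_{\tilde z}$ is commutative. The superspecial points form a single class under prime-to-$p$ isometries \cite[\S2]{IKO}, and such isometries extend to the universal deformations. By \ref{invariant} we may therefore assume that $z$ is a product of supersingular elliptic curves.

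Let $P$ be the product of $g$ modular curves of level $N$, and put $P'=P\times_{X_N}\overline{Z}$. By \ref{contract}, $P'$ is smooth above the open subset of $P$ where at most one factor is supersingular. The complement of this open subset has dimension $g-2$.

Let $B$ be the completed local ring of $\overline{Z}$ at $\tilde z$. It is a normal domain. The completed local ring $B'$ of $P'$ at $\tilde z$ is the quotient of $B$ by $\dim B-g$ elements. So $\Spec B'$ is connected in dimension $g-1$. It is also regular outside a closed subset of dimension $g-2$. Hence its ordinary locus is irreducible.

This ordinary locus is a torsor under $M_{\tilde z}$ over the ordinary locus of the completion of $P$. By \ref{product} it is dominated by the product of $g$ Igusa towers, which has the commutative group $(\Z_p^\times)^g$. So $M_{\tilde z}$ is commutative.

At $z$, the initial form of the Hasse invariant is the determinant of the generic symmetric matrix (see \cite{Ko}). This polynomial is irreducible, so $D$ is analytically irreducible at $z$. The inertia groups in question are therefore conjugate in $M_{\tilde z}$, hence equal.
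\end{proof}

\begin{prop}\label{allisog}
The torsor $Z$ is split over $\bI$.
\end{prop}

\begin{proof}
Let $Z_0$ be a connected component of $Z_N$, with Galois group $M_0$. Let $Z_0^*$ be the normalization in $Z_0$ of the minimal compactification of $X_N$, and $n$ its dimension.

The Hasse invariant defines an ample divisor on $Z_0^*$. This divisor meets the boundary in dimension at most $n-g-1\leq n-3$. By \ref{connected}, any two of its components are joined by a chain in which consecutive components meet, above $X_N$, in dimension $n-2$.

By \ref{contract}, such an intersection lies above the locus of $p$-rank $\leq g-2$. This locus has pure dimension $n-2$ \cite{Ko}, and each of its components contains a superspecial point. Indeed, it is irreducible for $g\geq3$ \cite{CO2}, and for $g=2$ see \cite{KO}. So consecutive components meet above a superspecial point. By \ref{superspecial}, all the components have the same inertia group $I$, which is therefore normal in $M_0$.

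By \ref{boundary} and purity, $Z_0/I$ extends to a cover of $X_N^{\mathrm{tor}}$. This variety has a smooth proper lift to $W(k)$ \cite[IV.6.7]{FC}. Its complex fiber is simply connected. Indeed, for $g\geq2$ the principal congruence subgroup of level $N$ is generated by $N$-th powers of transvections \cite{Me}, and these are loops around boundary divisors. So $X_N^{\mathrm{tor}}$ is simply connected \cite[X \S2]{SGA1}, and $M_0=I$.

We have shown that the whole monodromy of $Z_N$ is attained on the formal curve $i$ at any point of $p$-rank $g-1$. Take this point to be a product of elliptic curves. By \ref{product}, $Z_N$ is split along $i$ by the Igusa cover of some level $p^m$.

Let $Z'$ be the trivial $(\Z/p^m)^\times$-torsor over $\bI$, on which $\bG$ acts through the unit part of the determinant of $\GL_g(\Q_p)$. Along $i$, the torsor $Z'_N$ is this Igusa cover. The preceding conclusion applies to $Z\times Z'$. It shows that the monodromy of $Z_N$ factors through that of $Z'_N$. Since $Z'$ is split over $\bI$, so is $Z$.
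\end{proof}

\section{End of the Proofs}

\subsection{Proof of Theorem \ref{split}} By \ref{endcurve} we may assume $g\geq2$. Let $Y$ and $Q$ be as in \ref{galois}. By \ref{lift}, the automorphisms of $Y$ lying over elements of $J$ form an extension
\[1\ra Q\ra\widetilde{J}\ra J\ra1.\]
By \ref{commute} they commute with $H$.Let $\psi:\widetilde{J}\ra M$ be any homomorphism to a finite group, and let $Z=Y\times^QM$. We let $H$ act on $Z$ through $Y$, and $\gamma\in\widetilde{J}$ by $(y,m)\gamma=(y\gamma,\psi(\gamma)^{-1}m)$. Then $Q$ acts trivially, so $Z$ is a $\bG$-equivariant $M$-torsor. It is split by \ref{allisog}. Since $Y$ is connected, this means that $\psi(Q)=1$.

Take first for $\psi$ the conjugation action on $Q$. We find that $Q$ is commutative. By the last assertion of \ref{lift}, it is then central in $\widetilde{J}$.

By \ref{product}, we can choose a lift $\bI_1^g\ra Y$. Each element of $J_1^g$ has a unique lift to $\widetilde{J}$ compatible with this map. So the extension splits over $J_1^g$, and by \ref{steinberg}(iii) it is isomorphic to $Q\times J$. Taking for $\psi$ the projection to $Q$, we obtain $Q=1$. This proves \ref{split}, and with it \ref{main}(i). \qed

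\subsection{Proof of Theorem \ref{main}(ii)} We may replace $L$ by its Galois closure. By \ref{chai} it defines a connected torsor $Y\ra\bI$ under a finite group $Q$. By \ref{index}, the outer action of $H$ on $Q$ is trivial. So the automorphisms of $Y$ which lie over $H$ and commute with $Q$ form a central extension $E$ of $H$ by the center of $Q$. The quotient of $Y$ by this center is $H$-equivariant, hence equal to $\bI$ by \ref{split}. Thus $Q$ is commutative. By \ref{descent}, $E$ is a topological extension.

Let $E_1$ be the restriction of $E$ to the first factor $H_1=\SL_2(\A_f^S)$ in \ref{tower}(c). We claim that the map
\begin{equation}\label{classes}
\Hom(Q,\mathbb{R}/\Z)\longrightarrow H^2(H_1,\mathbb{R}/\Z),\qquad\chi\longmapsto\chi_*E_1
\end{equation}
is injective. Suppose $\chi_*E_1$ splits. As $H_1$ is perfect, $E_1/\ker\chi$ splits. By \ref{steinberg}(i), $E/\ker\chi$ then splits uniquely over every finite product of the groups $\Sp_{2g}(\Q_\ell)$. For almost all $\ell$ the group $\Sp_{2g}(\Z_\ell)$ is perfect, so on it this splitting agrees with that of \ref{descent}. Hence $E/\ker\chi$ splits over $H$. Then $Y/\ker\chi$ is $H$-equivariant, and $\chi=0$ by \ref{split}.

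To bound the image of \eqref{classes}, we follow an argument of Deligne \cite{De}. Restrict $Y$ to a coordinate curve $\bI_1\ra\bI$ in the first factor. We get a $Q$-torsor with an action of $E_1$. The argument of \ref{commute} shows that this action descends to a level $I_n$ as in \ref{curve}. The inverse image of $\Gamma$ in $E_1$ acts on the corresponding ring $B$. By \ref{finite}, it has a subgroup of finite index which meets $Q$ trivially. So $E_1$ splits over a subgroup of finite index of $\Gamma$.

By \ref{quaternion}(i), such subgroups are open in $G(\Q)$ for the topology of $G(\Q_S)=\prod_{v\in S}G(\Q_v)$. In particular, any two splittings over open subgroups agree on a smaller one. Let $E_\Q$ be the inverse image of $G(\Q)$ in $E_1$. The images of the splittings form a basis of neighborhoods of $1$ for a group topology on $E_\Q$. The completion $E_S$ is a central extension of $G(\Q_S)$ by $Q$.

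The quotient of $E_1\times E_S$ by the diagonal copy of $Q$ is a central extension of $G(\A_f)$ by $Q$. It restricts to $E_1$ on $H_1$, and the diagonal copy of $E_\Q/Q$ splits it over $G(\Q)$. Pull it back to $G(\A)$ and apply \ref{quaternion}(ii). We find that the image of \eqref{classes} has order at most $2$. Hence $|Q|\leq2$. \qed

\begin{rem}\label{theta}
Let $p$ be odd, and let $\theta$ be the standard theta constant. Then $\theta^2$ is a modular form of weight one. Since the Hodge bundle is trivialized on the Igusa tower, $\theta^2$ defines an element of $F$. By the transformation laws of theta series, its Hecke translates differ from it by squares. It is not itself a square, because along a coordinate curve it has odd order at the supersingular points of every Igusa curve. So $F(\theta)$ is a quadratic extension as in \ref{main}(ii).
\end{rem}

\subsection{Proof of Corollary \ref{traces}} Let $S$ be the set of primes dividing $Np$, and let $h\in H$. The two projections of the Hecke correspondence attached to $h$ are defined over a finite field. The two pullbacks of the universal abelian scheme are isogenous over a finite extension of this field. So, on a dense open subset, the two pullbacks of $\tau$ have the same Frobenius traces. They are semisimple, hence isomorphic by Chebotarev's theorem. It follows that the kernel of $\tau$ on $\Gal(F^{\sep}/F)$ is stable under every lift of $h$.

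The group $\tau(\Gal(F^{\sep}/F))$ is a compact $\ell$-adic Lie group. It is topologically finitely generated, so it is the inverse limit of its quotients by open characteristic subgroups. Each of these quotients defines an extension of $F$ which satisfies the hypothesis of \ref{main}(ii). So they all have order at most $2$, and so does their limit.

Finally, this group is normal in the image of $\tau$, hence central. If $\tau$ is irreducible, it is contained in $\{\pm1\}$. \qed

\end{document}
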